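\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rems}[thm]{Remarks}
\newenvironment{pf}{\noindent{\em Proof\/:}}{\hfill$\Box$\par\medskip}
\renewcommand{\labelenumi}{{\upshape(\roman{enumi})}}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PR}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title{Very ample linear systems and syzygies\\ of projective varieties}
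\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $L$ be an ample line bundle on a smooth projective variety $X$ of
dimension $n$, with canonical bundle $K$. (The ground field is always $\C$,
and line bundles are often written additively.) One says that $L$ has
property $N_0$ if it embeds $X$ as a projectively normal variety. It has
property $N_p$, for $p\ge1$, if in addition the ideal of $X$ is generated by
quadrics and the first $p-1$ modules of syzygies among them are generated by
linear relations.

When $X$ is a curve, $K+A$ has property $N_p$ as soon as $\deg A\ge p+3$
(Green's theorem \cite{G1}). In higher dimensions, the general results concern
multiples of a line bundle. For $p\ge1$ and $m\ge n+1+p$, the bundle $K+mA$
has property $N_p$ if $A$ is very ample \cite{EL}, or ample and
base-point-free \cite{BaL}. Mukai's conjecture, which asks for the same
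with $m\ge n+2+p$ when $A$ is merely ample, has recently been disproved for
$p=0$ \cite{CM}.

Abelian varieties are the test case for line bundles which are not multiples.
Debarre, Hulek and Spandaw proved that a generic polarization of type
$(1,\ldots,1,d)$ is very ample for $d>2^n$ \cite{DHS}. Following
\cite{P,LPP,KL,C}, Ito showed that it has property $N_p$ for
$d\ge\sum_{i=0}^n(p+2)^i$ \cite{I}. This bound grows like $p^n$, whereas Gross
and Popescu had predicted a bound linear in $p$ for abelian surfaces \cite{GP}.

In this article we prove that Green's theorem holds on {\em every} smooth
projective variety, up to constants $c$ and $C$ which depend only on $n$:
\begin{quote}
{\em If $L$ is ample, if $L-cK$ is nef and if every curve on $X$ has
$L$-degree at least $C(p+1)$, then $L$ has property $N_p$}
\end{quote}
(see theorem~\ref{main} and corollary~\ref{adjoint}). The hypothesis is
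numerical, and involves no genericity or divisibility. On a variety without
smooth rational curves, one curve of degree at most $p+2$ is enough to make
$N_p$ fail (see proposition~\ref{necessary}). Hence on such a variety, when
$L-cK$ is nef, the step at which the resolution ceases to be linear is the least
degree of a curve, up to a factor which depends only on $n$.

The main step compares syzygies with higher order very ampleness. We show
that if $L-cK$ is nef, and if $L$ separates all finite schemes of length at
most a fixed multiple of $p+1$, then $L$ has property $N_p$ (see
theorem~\ref{secant}). For curves, a sharp statement of this kind is the
secant conjecture of Green and Lazarsfeld \cite{GL}.

As in \cite{G2,BEL,LPP}, we apply a vanishing theorem on a power of $X$.
The usual way to produce the required multiplier ideal is to treat the
diagonals one by one, at a cost proportional to $p$. We treat them all at
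once, by means of an interpolation determinant at fat points. We do not
compute its multiplier ideal. Only the alternating part matters, and this
part can be found by letting the fat points collide. The use of alternating
sections and determinants in this subject goes back to Voisin \cite{V}; see
also \cite{ELY,A}. Our estimate of the determinant from below is of the kind
used in transcendence theory \cite{Lau}.

For the abelian varieties of \cite{DHS}, the theorem gives property $N_p$ for
$p$ up to a fixed multiple of $d$, which is the correct order of growth (see
corollary~\ref{abelian}). The constants are explicit but very large. For
small $p$ they do not improve on \cite{DHS} or \cite{I}, and we do not
address the sharp bound for very ampleness conjectured in \cite{DHS}.

\section{Linear systems and curves of small degree}\label{curves}

In this section we relate very ampleness to the number
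\[
     \delta(L)=\min\{L\cdot\Gamma;\ \Gamma\subset X
     \text{ an irreducible curve}\}.
\]
We say that $L$ {\em separates schemes of length $\ell$} if the restriction
$H^0(X,L)\to H^0(Z,L|_Z)$ is surjective for every finite subscheme $Z$ of
length at most $\ell$. (This is also called $(\ell-1)$-very ampleness.)

We begin with a necessary condition, which is essentially contained in
\cite{EGHP}.

\begin{pro}\label{necessary} Assume that $X$ contains no smooth rational
curve. If $L$ has property $N_p$, then $\delta(L)\ge p+3$.
\end{pro}
\begin{pf} Embed $X$ by $|L|$. An irreducible curve on $X$ of degree $e$
is not a rational normal curve, hence spans a linear space of dimension
$s\le e-1$. A general hyperplane of this space has dimension $s-1$ and contains
$e\ge s+1$ points of $X$.

Let $k\ge1$ be the least integer for which some linear space $\Lambda$ of
dimension $k$ contains $k+2$ points of $X$. By the above,
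$k\le\delta(L)-2$ and $\Lambda\cap X$ contains no curve. By
\cite[theorem~1.1]{EGHP}, property $N_p$ implies that a finite intersection of
$X$ with a linear space of dimension $k\le p$ has length at most $k+1$.
Therefore $k\ge p+1$.
\end{pf}

We shall need the following facts about multiplier ideals. Let $\fa$ be a
non-zero ideal sheaf on a smooth projective variety $Y$, let $\mu:Y'\to Y$ be
a log resolution, with $\fa\cdot\cO_{Y'}=\cO_{Y'}(-F)$, and let $\gamma>0$ be
rational. The ideal
\[
     \cJ(\fa^\gamma)=\mu_*\cO_{Y'}(K_{Y'/Y}-\lfloor\gamma F\rfloor)
\]
does not depend on $\mu$. If $N$ is a line bundle on $Y$, the
Kawamata--Viehweg--Nadel theorem \cite[\S9.4]{La} says that
\begin{equation}\label{nadel}
     H^1(Y,N\otimes\cJ(\fa^\gamma))=0\quad
     \text{if $\mu^*(N-K_Y)-\gamma F$ is nef and big.}
\end{equation}
Moreover $\cJ(\fa^{\dim Y})\subset\fa$, by Skoda's theorem
\cite[theorem~9.6.21]{La}.

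For the rest of this section, we assume that $L$ is ample and that $L-2K$ is
nef. In particular $L-K$ is ample. Set
\[
     m=2+\binom{3n+1}{n},\qquad \sigma=(n+1)m+2n+3,\qquad
     k=n+3n(1+n\sigma).
\]
By a theorem of Demailly \cite{D2}, valid for any ample $L$, the line bundle
$H=2K+mL$ is very ample. Let $P=K+(n+1)H$. Both $\sigma L-H$ and
$\sigma L-P=(2n+3)(L-K)$ are ample. By Kodaira's theorem, $H^1(X,P)=0$ and
$P$ is $0$-regular with respect to $H$, hence globally generated. The bundle
\[
     T_X\otimes P\cong\Omega_X^{n-1}((n+1)H)
\]
is globally generated as well, being a quotient of
$\Omega^{n-1}_{\PR}(n+1)|_X$.

The next two arguments follow the differentiation method of \cite{ELN}, an
algebraic counterpart of \cite{D1}. We need a bound which is linear in the
length, for arbitrary finite schemes.

\begin{lem}\label{derive} Let $N$ be a line bundle and $I$ an ideal sheaf on
$X$, and let $0\le u\le w$. If some section of $N\otimes I^w$ has
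multiplicity at most $u$ at a point $y$, then some section of
$(N+uP)\otimes I^{w-u}$ does not vanish at $y$ (as a section of $N+uP$).
\end{lem}
\begin{pf} The sheaf of differential operators of order at most one from $N$
to $N+P$ is an extension of $T_X\otimes P$ by $P$. Since $H^1(X,P)=0$, the
symbols of the global operators span the fibre of $T_X\otimes P$ at $y$.
Hence, if a section has positive multiplicity at $y$, one of these operators
lowers the multiplicity by one. If the multiplicity is zero, multiplication by
a suitable section of $P$ keeps it zero. In both cases the exponent of $I$
drops by at most one. We repeat this $u$ times.
\end{pf}

\begin{pro}\label{nef} Let $I$ be the ideal of a finite subscheme of $X$ of
length at most $\ell$, and let $\pi:X'\to X$ be its blow-up, with exceptional
divisor $E$. If $\pi^*L-3nE$ is not nef, there is a subvariety $V$ of $X$ of
dimension $v\ge1$ such that
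\[
     L^v\cdot V\le n!\,k^n\ell.
\]
\end{pro}
\begin{pf} Let $\Gamma'$ be an irreducible curve on which $\pi^*L-3nE$ has
negative degree. Since $-E$ is $\pi$-ample, $\Gamma=\pi(\Gamma')$ is a curve.
For $j=0,\ldots,n$, set
\[
     L_j=L+jP,\qquad D_j=\pi^*L_j-(k-j)E.
\]
For $u\ge1$, let $\fb_{j,u}\subset\cO_X$ be the base ideal of the subspace
\[
     W_{j,u}=H^0(X,uL_j\otimes I^{u(k-j)})\subset H^0(X,uL_j).
\]
Let $B_j$ be the set of common zeroes of the ideals $\fb_{j,u}$, $u\ge1$. We
have $W_{j,u}\subset H^0(X',uD_j)$, with equality for $u\gg0$. Since
\[
     D_n\cdot\Gamma'\le(1+n\sigma)(\pi^*L-3nE)\cdot\Gamma'<0,
\]
the curve $\Gamma$ lies in $B_n$.

By lemma~\ref{derive}, every element of $W_{j,u}$ has multiplicity greater than
$u$ at every point of $B_{j+1}$. In particular $B_{j+1}\subset B_j$, and we can
choose irreducible components $V_j$ of $B_j$ with
\[
     \Gamma\subset V_n\subset\cdots\subset V_0.
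\]
These $n+1$ varieties have dimensions between $1$ and $n$. Hence
$V_j=V_{j+1}$ for some $j$, which we now fix.

Let $\mult(I)$ be the sum of the Hilbert--Samuel multiplicities of $I$ at its
zeroes. Lech's inequality \cite{Le} says that $\mult(I)\le n!\,\ell$. Counting
the conditions imposed by the powers of $I$, we get
\begin{equation}\label{volume}
     \vol(D_j)\ge L_j^n-k^n\mult(I)\ge L_j^n-n!\,k^n\ell.
\end{equation}
If $D_j$ is not big, then $L^n\le L_j^n\le n!\,k^n\ell$ and we take $V=X$.

Assume that $D_j$ is big, and take $V=V_j$, so that $1\le v\le n-1$. Let $u$
be sufficiently divisible. Then $\fb=\fb_{j,u}$ has zero set $B_j$. In the
local ring of $X$ along $V$, it is therefore primary to the maximal ideal, and
it is contained in the $u$-th power of that ideal. Its multiplicity there
satisfies $\mult_V(\fb)\ge u^{n-v}$.

Let $\nu$ be the blow-up of $X$ along $\fb$, with exceptional divisor $F$. The
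divisors $N=\nu^*(uL_j)$ and $Q=N-F$ are nef, hence
\[
     N^n-Q^n=\sum_{i=0}^{n-1}N^i\cdot Q^{n-1-i}\cdot F
     \ge N^v\cdot Q^{n-1-v}\cdot F.
\]
Every component of $F$ contributes non-negatively to the last number. The
fibre of $F$ over the generic point of $V$ has $Q$-degree $\mult_V(\fb)$
\cite[\S4.3]{F}. Keeping only the components which dominate $V$, we obtain
\[
     u^nL_j^n-Q^n\ge\mult_V(\fb)\,(uL_j)^v\cdot V\ge u^n\,L^v\cdot V.
\]
Now $Q^n$ is the moving self-intersection number of $|uD_j|$. By Fujita's
theorem \cite[theorem~11.4.11]{La}, the upper limit of $Q^n/u^n$ is
$\vol(D_j)$. Thus $L^v\cdot V\le L_j^n-\vol(D_j)$, and we conclude by
(\ref{volume}).
\end{pf}

\begin{thm}\label{separate} Let $C_1=n!\,k^n\sigma^n$. If $L$ is ample,
$L-2K$ is nef and $\delta(L)\ge C_1\ell$, then $L$ separates schemes of
length $\ell$.
\end{thm}
\begin{pf} We keep the notation of proposition~\ref{nef}. If there were a
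subvariety $V$ as in that proposition, its intersection with $v-1$ general
members of $|H|$ would be a curve of $L$-degree at most
$\sigma^{v-1}L^v\cdot V<C_1\ell$. Hence $\pi^*L-3nE$ is nef, and
\[
     \pi^*(L-K)-nE=\tfrac13(\pi^*L-3nE)+\pi^*(\tfrac23L-K)
\]
is nef and big. By (\ref{nadel}), $H^1(X,L\otimes\cJ(I^n))=0$. The ideal
$\cJ(I^n)$ is contained in $I$, and the quotient has finite support. It follows
that $H^1(X,L\otimes I)=0$.
\end{pf}

\section{Degeneration of fat points}\label{fat}

\subsection{The interpolation determinant}

Fix integers $a\ge b\ge1$ and $r\ge1$. For $x\in X$, the fat point defined by
$\fm_x^a$ has length
\[
     \rho_a=\binom{n+a-1}{n}.
\]
Let $B$ be a line bundle on $X$. In this section and the next, we assume that
\begin{equation}\label{hyp}
     \text{{\em $B$ separates schemes of length $\rho_a+r\rho_b$.}}
\end{equation}

Let $J_a$ be the bundle of principal parts whose fibre at $x$ is
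$B/\fm_x^aB$. It has rank $\rho_a$ and a filtration with quotients
$\operatorname{Sym}^i\Omega_X\otimes B$, for $0\le i<a$. Hence
\begin{equation}\label{chern}
     \det J_a\equiv\rho_a\Big(B+\frac{a-1}{n+1}K\Big).
\end{equation}

Let $Y=X^{r+1}$, with points $(x_0,\ldots,x_r)$ and projections
$p_0,\ldots,p_r$. For $i=1,\ldots,r$, let $\Delta_i$ be the diagonal
$\{x_i=x_0\}$. We consider the evaluation map
\[
     H^0(X,B)\otimes\cO_Y\to\cE=p_0^*J_a\oplus\bigoplus_{i=1}^rp_i^*J_b.
\]
Let $\fd\subset\cO_Y$ be the ideal generated by its minors of size
$\rho_a+r\rho_b$. It is non-zero by (\ref{hyp}), and $\fd\otimes\det\cE$ is
globally generated by construction.

\begin{pro}\label{lower} The ideal $\fd$ vanishes to order at least
$(a-b)\rho_b$ along each $\Delta_i$.
\end{pro}
\begin{pf} Near a point of $\Delta_i$, we use the same analytic coordinates
and the same trivialization of $B$ for $x_0$ and $x_i$. Among the rows of the
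evaluation matrix are
\[
     s\mapsto\partial^\alpha s(x_0)\quad(|\alpha|<a),\qquad
     s\mapsto\partial^\beta s(x_i)\quad(|\beta|<b).
\]
By row operations, we may replace the rows of the second kind with
\[
     s\mapsto\partial^\beta s(x_i)-\sum_{|\alpha|<a-|\beta|}
     \frac{(x_i-x_0)^\alpha}{\alpha!}\,\partial^{\alpha+\beta}s(x_0).
\]
By Taylor's formula, each of these $\rho_b$ rows vanishes to order at least
$a-b$ along $\Delta_i$.
\end{pf}

\subsection{One-parameter degenerations}

We now want to bound the order of $\fd$ from above, in whatever way the points
come together. Let $R=\C[[t]]$ and consider an arc
\[
     x=(x_0,\ldots,x_r):\Spec R\to Y
\]
such that the $R$-valued points $x_0,\ldots,x_r$ of $X$ are pairwise distinct.
We write $\ord_x$ for the order in $t$ of the pull-back of an ideal or of a
section.

Choose an affine open set $U\subset X$ which contains the limit points
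$x_i(0)$ and on which $B$ is trivial. Let $S=\cO(U)\otimes_\C R$, and let $I_i$
be the kernel of the evaluation $g\mapsto g(x_i)$ from $S$ to $R$. The
$R$-modules $I_i^j/I_i^{j+1}$ are free of finite rank, and
\[
     x^*\cE=S/I_0^a\oplus S/I_1^b\oplus\cdots\oplus S/I_r^b.
\]
For $i=1,\ldots,r$, we set
\begin{align*}
     e_i&=\min\{\ord_t g(x_i);\ g\in I_0\},\\
     f_i&=\min\{\ord_t h(x_i);\ h\in I_0\cap\cdots\cap I_{i-1}\}.
\end{align*}
Then $e_i\le f_i<\infty$. Since $I_0$ is generated by the elements
$g-g(x_0)$ with $g\in\cO(U)$, the number $e_i$ is the order of the ideal of
$\Delta_i$ along $x$.

\begin{pro}\label{upper} With this notation, the following holds.
\begin{enumerate}
\item $\ord_x\fd\le\rho_b\sum_{i=1}^r(ae_i+bf_i)$.
\item For all $s_1,\ldots,s_r\in I_0$, one has
$\ord_t\det\big(s_j(x_i)\big)_{1\le i,j\le r}\ge\sum_{i=1}^rf_i$.
\end{enumerate}
\end{pro}
\begin{pf} We use two elementary facts. First, the colength of a submodule of
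a free $R$-module of finite rank is the least order of a maximal minor of a
matrix of generators. Secondly, the colength of the image of a map
$(\phi_i):T\to\bigoplus F_i$ is the sum of the colengths of the submodules
\[
     \phi_i\Big(\bigcap_{j<i}\ker\phi_j\Big)\subset F_i.
\]
Applied to the map $I_0\to R^r$ given by evaluation at $x_1,\ldots,x_r$, they
prove (ii).

To prove (i), let $\bar S$ be the image of $S$ in $x^*\cE$. It is a free
$R$-module of rank at most $\rho_a+r\rho_b$. Hence $\bar S/t\bar S$ is the ring
of a finite subscheme of $U$ of at most this length, namely the flat limit of
the fat points. By (\ref{hyp}) and Nakayama's lemma, $H^0(X,B)\otimes R$ maps
onto $\bar S$. Therefore $\ord_x\fd$ is the colength of $\bar S$ in $x^*\cE$.

We compute this colength one summand at a time. The summand $S/I_0^a$
contributes nothing. For $i\ge1$, choose $g$ and $h$ at which the minima
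defining $e_i$ and $f_i$ are attained. Then
\[
     g^ah^b\in I_0^a\cap I_1^b\cap\cdots\cap I_{i-1}^b,
\]
so that the $i$-th summand contributes at most the length of the cokernel of
multiplication by $g^ah^b$ on $S/I_i^b$. On each $I_i^j/I_i^{j+1}$, this
endomorphism is the scalar $g(x_i)^ah(x_i)^b$. Its determinant thus has order
$\rho_b(ae_i+bf_i)$. This proves (i).
\end{pf}

\section{The multiplier ideal}\label{multiplier}

We keep the notation of \S\ref{fat}. From now on, we take
\[
     a=(3n+1)b,\qquad\gamma=\frac1{3b\rho_b},\qquad\cJ=\cJ(\fd^\gamma).
\]
Note that $a$ and $\gamma$ do not depend on $r$.

Let $L$ be any globally generated line bundle on $X$, let $W=H^0(X,L)$, and
define the vector bundle $M_L$ by
\[
     0\to M_L\to W\otimes\cO_X\to L\to0.
\]
Set $\cL=p_1^*L\otimes\cdots\otimes p_r^*L$, so that
$p_{0*}\cL=W^{\otimes r}\otimes\cO_X$. We regard $\bigwedge^rM_L$ as the
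subsheaf of alternating tensors in $M_L^{\otimes r}$.

\begin{pro}\label{summand} The sheaf $\cG=p_{0*}(\cJ\otimes\cL)$ satisfies
\[
     \textstyle\bigwedge^rM_L\subset\cG\subset M_L^{\otimes r}.
\]
In particular, $\bigwedge^rM_L$ is a direct summand of $\cG$.
\end{pro}
\begin{pf} By proposition~\ref{lower}, $\fd^\gamma$ has order at least
$\gamma(a-b)\rho_b=n$ along $\Delta_i$. The exceptional divisor of the blow-up
of $\Delta_i$ has discrepancy $n-1$. Hence $\cJ$ vanishes on $\Delta_i$. The
local sections of $p_{0*}\cL$ which vanish on $\Delta_i$ form the subbundle
$W^{\otimes(i-1)}\otimes M_L\otimes W^{\otimes(r-i)}$, and the intersection of
these $r$ subbundles is $M_L^{\otimes r}$. This proves the second inclusion.

For the first one, let $s_1,\ldots,s_r$ be sections of $M_L$ over an open set
$U_0$ of $X$. We view them as sections $s_j(x_0,y)$ of $\cO\boxtimes L$ over
$U_0\times X$ which vanish for $y=x_0$. Their exterior product is the section
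\[
     \omega=\det\big(s_j(x_0,x_i)\big)_{1\le i,j\le r}
\]
of $\cL$ over $U_0\times X^r$. We may assume $\omega\ne0$. Let $\mu:Y'\to Y$ be
a log resolution of $\fd$ and of the ideals of the $\Delta_i$. Let $G$ be a
prime divisor on $Y'$ which meets $\mu^{-1}(U_0\times X^r)$, and let $k_G$ be
its coefficient in $K_{Y'/Y}$. We have to show that
\begin{equation}\label{goal}
     \gamma\ord_G\fd<k_G+1+\ord_G\omega.
\end{equation}

Take an arc transverse to $G$ at a general point, and let $x$ be its image in
$Y$. Near that point, the inverse image of each locus $\{x_i=x_j\}$ is
contained in $G$. Hence $x_0,\ldots,x_r$ are pairwise distinct. Moreover $\fd$,
$\omega$ and the ideals of the $\Delta_i$ have the same orders along $x$ as
along $G$. We apply proposition~\ref{upper}, with an open set $U$ on which $L$
is also trivial. The sections $s_j(x_0,\cdot)$ become elements of $I_0$, and we
get
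\begin{align*}
     \gamma\ord_G\fd&\le(n+\tfrac13)\sum e_i+\tfrac13\sum f_i\\
                    &\le(n-\tfrac13)\sum e_i+\sum f_i\\
                    &\le(n-\tfrac13)\sum e_i+\ord_G\omega.
\end{align*}

Let $z_1,\ldots,z_n$ be local parameters on $X$ at $x_0(0)$. For each $i$ such
that $x(0)\in\Delta_i$, the ideal of $\Delta_i$ is generated at $x(0)$ by the
$n$ functions $u_{ij}=p_i^*z_j-p_0^*z_j$. For the other $i$, we have $e_i=0$.
Taken together, the $u_{ij}$ are part of a regular system of parameters on $Y$.
A reduced normal crossing divisor is log canonical, hence
\[
     k_G+1\ge\sum_{i,j}\ord_Gu_{ij}\ge n\sum e_i.
\]
As $k_G+1>0$, this gives $(n-\frac13)\sum e_i<k_G+1$, which proves
(\ref{goal}).

Finally, the antisymmetrization $M_L^{\otimes r}\to\bigwedge^rM_L$ restricts
to a retraction of $\cG$ onto $\bigwedge^rM_L$.
\end{pf}

\section{Property $N_p$ in the case $\delta(L)\ge C(p+1)$}

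It remains to choose $b$. We set
\[
     b=(3n+1)^n,\qquad a=(3n+1)b,\qquad c=2b,\qquad
     C_2=2\rho_a,\qquad C=C_1C_2,
\]
with $C_1$ as in theorem~\ref{separate}. All these numbers depend only on $n$.

\begin{pro}\label{vanishing} Let $r\ge1$. Let $B$ be an ample line bundle
which separates schemes of length $\rho_a+r\rho_b$ and for which $B-cK$ is
nef. Let $L$ and $N$ be line bundles such that $L$ is globally generated and
$L-B$ and $N-B$ are nef. Then
\[
     \textstyle H^1(X,\bigwedge^rM_L\otimes N)=0.
\]
\end{pro}
\begin{pf} By (\ref{chern}), we have
$\gamma\det\cE\equiv\sum_{i=0}^rp_i^*(\alpha_iB+\beta_iK)$, where
\[
     \alpha_0=\frac{\rho_a}{3b\rho_b},\quad
     \beta_0=\alpha_0\,\frac{a-1}{n+1},\qquad
     \alpha_i=\frac1{3b},\quad
     \beta_i=\alpha_i\,\frac{b-1}{n+1}\quad(i\ge1).
\]
Since
\[
     \frac{\rho_a}{\rho_b}=\prod_{j=0}^{n-1}\frac{a+j}{b+j}
     \le\Big(\frac ab\Big)^n=b,
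\]
we find $\alpha_i\le\frac13$ and $0\le\beta_i\le b$ for all $i$. Set
$\theta_i=(1+\beta_i)/c$. As $b\ge4$, we have $0<\theta_i\le\frac58$. Hence
\[
     B-K-(\alpha_iB+\beta_iK)=(1-\alpha_i-\theta_i)B+\theta_i(B-cK)
\]
is ample. It follows that $p_0^*N+\cL-K_Y-\gamma\det\cE$ is ample on $Y$.

Let $\mu$ be a log resolution of $\fd$, and $F$ the divisor defined by $\fd$ on
it. Then $\mu^*\det\cE-F$ is globally generated, so that
$\mu^*(p_0^*N+\cL-K_Y)-\gamma F$ is nef and big. By (\ref{nadel}),
\[
     H^1(Y,p_0^*N\otimes\cL\otimes\cJ)=0.
\]
The Leray spectral sequence for $p_0$ embeds $H^1(X,\cG\otimes N)$ in this
group. The proposition now follows from proposition~\ref{summand}.
\end{pf}

Recall that a very ample line bundle $L$ has property $N_p$ if
\[
     \textstyle H^1(X,\bigwedge^rM_L\otimes L^{\otimes j})=0
     \qquad\text{for $1\le r\le p+1$ and $j\ge1$}
\]
\cite[lemma~1.6]{EL}.

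\begin{thm}\label{secant} Let $L$ be a line bundle such that $L-cK$ is nef,
and let $p\ge0$. If $L$ separates schemes of length $C_2(p+1)$, then $L$ has
property $N_p$.
\end{thm}
\begin{pf} The line bundle $L$ is very ample, since $C_2\ge2$. For $r\le p+1$,
we have $\rho_a+r\rho_b\le C_2(p+1)$. We apply proposition~\ref{vanishing} with
$B=L$ and $N=jL$.
\end{pf}

\begin{thm}\label{main} Let $X$ be a smooth projective variety of
dimension~$n$, let $L$ be an ample line bundle such that $L-cK$ is nef, and
let $p\ge0$.
\begin{enumerate}
\item If $\delta(L)\ge C(p+1)$, then $L$ is very ample and has property $N_p$.
\item If $\delta(L)\le p+2$ and $X$ contains no smooth rational curve, then
$L$ does not have property $N_p$.
\end{enumerate}
\end{thm}
\begin{pf} Since $c\ge2$, the line bundle $L-2K$ is nef. Under the hypothesis
of (i), theorem~\ref{separate} shows that $L$ separates schemes of length
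$C_2(p+1)$, and theorem~\ref{secant} applies. Assertion (ii) is
proposition~\ref{necessary}.
\end{pf}

Written for adjoint bundles, this takes the shape of Green's theorem.

\begin{cor}\label{adjoint} Let $A$ be an ample line bundle on a smooth
projective variety of dimension $n$. If $\delta(A)\ge c(n+1)+C(p+1)$, then
$cK+A$ has property $N_p$.
\end{cor}
\begin{pf} Let $\lambda=(n+1)/\delta(A)$. By the cone theorem \cite{M}, every
$K$-negative extremal ray contains a curve $\Gamma$ with
$-K\cdot\Gamma\le n+1$. Hence $K+\lambda A$ is nef. Therefore
\[
     L=cK+A=c(K+\lambda A)+(1-c\lambda)A
\]
is ample, and $\delta(L)\ge\delta(A)-c(n+1)\ge C(p+1)$.
\end{pf}

We finally return to the varieties of \cite{DHS}.

\begin{cor}\label{abelian} Let $(X,L)$ be a polarized abelian variety of
dimension $n$, of type $(d_1,\ldots,d_n)$ and of Picard number one. If
$nd_n\ge C(p+1)$, then $L$ has property $N_p$. Conversely, if $L$ has type
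$(1,\ldots,1,d)$ and property $N_p$, then $n!\,d\ge p+3$.
\end{cor}
\begin{pf} By the hard Lefschetz theorem, the class of every curve is
proportional to $L^{n-1}$. A symplectic basis shows that
$L^{n-1}/((n-1)!\,d_1\cdots d_{n-1})$ is a primitive integral class. Its degree
is $nd_n$, hence $\delta(L)\ge nd_n$. On the other hand,
$\delta(L)\le L^n$ when $L$ is very ample. Both assertions now follow from
theorem~\ref{main}.
\end{pf}

\begin{rems}\upshape\mbox{}
\begin{enumerate}
\item The same argument applies to a hyperk\"ahler manifold of Picard number
one, with ample generator $L$ and Beauville--Bogomolov form $q$. If
$q(L,H^2(X,\Z))=e\Z$ with $e>0$, then $\delta(L)\ge q(L)/e$. Hence $L$ has
property $N_p$ for $q(L)\ge eC(p+1)$. For K3 surfaces, the sharp bound is
Voisin's theorem \cite{V}.
\item The Koszul cohomology group $K_{p,1}(X,N;L)$ embeds in
$H^1(X,\bigwedge^{p+1}M_L\otimes N)$. Proposition~\ref{vanishing} is therefore
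also an effective vanishing theorem for syzygies of weight one. It requires the
separation of schemes of length linear in $p$, whereas the asymptotic theorem of
\cite{ELY} requires the separation of $p$-jets.
\item The constant $C$ must grow at least exponentially with $n$. Indeed, for
an abelian variety of Picard number one and type $(1,\ldots,1,d)$ with
$d=2^{n+1}-2$, we have $\delta(L)\ge nd$. But $N_0$ fails, because
$\binom{d+1}{2}<2^nd$.
\item Some hypothesis involving $K$ is needed, since a general line bundle of
degree $g-1$ on a curve of genus $g$ has no sections. The value $c=2$ is enough
for theorem~\ref{separate}. We do not know whether it is enough for
theorem~\ref{main}.
\end{enumerate}
\end{rems}

\end{document}
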